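\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\F{\mathbb F}\def\T{\mathbb T}
\def\cO{\mathcal O}\def\cS{\mathcal S}\def\bH{\mathbf H}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fn{\mathfrak n}
\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\tA{\widetilde A}
\def\Gl{\operatorname{Gl}}\def\Sl{\operatorname{Sl}}
\def\Nm{\operatorname{N}}\def\Reg{\operatorname{Reg}}
\def\Hom{\operatorname{Hom}}\def\Gal{\operatorname{Gal}}
\def\Spec{\operatorname{Spec}}\def\loc{\operatorname{loc}}
\def\res{\operatorname{res}}\def\pr{\operatorname{pr}}
\def\spe{\operatorname{sp}}\def\Rlim{\operatorname{Rlim}}
\begin{document}

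\title{$p$-adic zeta functions of totally complex fields via volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

We attach a $p$-adic zeta function to a totally complex number field $F$ by computing volumes of arithmetic quotients of $\Gl_n$ modulo powers of $p$. Let $2r\ge4$ be the degree of $F$. The function $\zeta_F$ has no critical values, so the objects to be interpolated are Borel's elements
\[
z_n=\frac{\zeta_F^*(1-n)}{\Reg_n}\;x_1\wedge\dots\wedge x_r\ \in\ {\bigwedge}^r K_{2n-1}(F)_\Q ,
\]
where the $x_k$ form a basis and $\Reg_n$ is their regulator. Let $p$ be odd and unramified in $F$, and let $n$ run through an odd residue class modulo $p-1$. We prove that the $z_n$ are, up to signs and Euler factors at $p$, the specializations of a single element of Iwasawa cohomology; see Theorem \ref{main}. The same holds for an even class that is not divisible by the full power of $2$ in $p-1$. Kummer congruences and $p$-adic analytic zeta functions follow; see Corollaries \ref{kummer} and \ref{Lp}.

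Such an interpolation is predicted by the conjectures of Kato \cite{Ka} and Perrin-Riou \cite{PR95}. Explicit conjectural congruences are formulated by Burns, Kurihara and Sano \cite{BKS}; see also \cite{BBS}. It is known for abelian fields through cyclotomic units \cite{HK,BKS}, and elliptic units play the same role over imaginary quadratic fields \cite{JL}. The $p$-adic $L$-functions of Katz and of Kings and Sprang \cite{KS,KS2} interpolate critical values of other Hecke characters, and exist only when $F$ contains a CM field. We know of no earlier construction for, say, a totally complex quartic field with Galois group $S_4$.

Our starting point is the paper \cite{GG} of Gillet and Grayson. They obtain the volume of $\Sl_k\R/\Sl_k\Z$ by counting lattice points, with reduction theory controlling the cusps, and then recast the computation in $p$-adic terms. Here lattice points are replaced by torsion points in an auxiliary characteristic $\ell$. Although $F$ need not act on any complex abelian variety of dimension $r$, it does act on a supersingular one when its primes above $\ell$ have degree two. Generators of those primes act as $r$ independent partial Frobenius maps. Because of this, the Euler class at the origin contains a product of $r$ regulators, and the torsion points make that class a coboundary. The reduction theory of Section \ref{sec:red} then moves the computation to one kind of cusp, where we find the $(n-1)$-st moment of a measure that does not depend on $n$.

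Several of the techniques are borrowed. Trivializing an Euler class with torsion points is due to Sullivan \cite{Su}; see also \cite{BCG}. Equivariant polylogarithms and their measures appear in \cite{BKL,KS,SV}, and we use Kings's description of the polylogarithm by trace maps \cite{Ki}. Letting Frobenius act on a sphere bundle is Quillen's idea \cite{Qu}; compare \cite{Cl}. Inverting a prime to remove boundary terms is in the spirit of \cite{BY}. What we believe to be new is the use of supersingular varieties with their partial Frobenius maps, and the comparison with Borel's elements.

We do not determine the signs. Nor do we treat fields with a real place or the remaining even classes; the obstacle for the latter is explained at the end of Section \ref{sec:padic}.

\section{Zeta elements}

Throughout, $F$ is totally complex of degree $2r\ge4$. It has ring of integers $\cO$, absolute discriminant $D$, class number $h$, and $w$ roots of unity. Fix a free complement $U$ to the roots of unity in $\cO^\times$, and pairwise nonconjugate embeddings $\sigma_1,\dots,\sigma_r:F\to\overline\Q\subset\C$. These give a complex structure on $F\otimes\R$, which we use to orient all $\cO$-lattices. We write $\Nm$ for the norm to $\Q$.

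Let $y_j$ be the bi-invariant holomorphic $(2j-1)$-form on $\Gl_n\C$ whose restriction to $U(n)$ represents the suspension of the Chern class $c_j$. The restriction $\beta_j$ of $2\pi\sqrt{-1}\,y_j$ to the positive Hermitian matrices is a real invariant form. It defines a primitive stable cohomology class of the discrete group $\Gl_n\C$, and so a map $\beta_j:K_{2j-1}(\C)\to\R$. For $j\ge2$ the space $K_{2j-1}(F)_\Q$ has dimension $r$. Choose a basis $x_1,\dots,x_r$ of it and put $\Reg_j=|\det\beta_j(\sigma_sx_k)|$. Borel showed that $\Reg_j\ne0$ and that $\zeta_F^*(1-j)/\Reg_j$ is rational, where $\zeta_F^*$ denotes the leading Taylor coefficient \cite{Bo74,Bo77}. Soul\'e's Chern class $c_j$ identifies $K_{2j-1}(F)\otimes\Q_p$ with $H^1(\cO[1/p],\Q_p(j))$, and $H^2(\cO[1/p],\Z_p(j))$ is finite \cite{So}. Both statements remain true if more primes are inverted.

\begin{definition}
For $n\ge2$ let
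\[
z_n=\frac{\zeta_F^*(1-n)}{\Reg_n}\,c_n(x_1)\wedge\dots\wedge c_n(x_r)\in{\bigwedge}^rH^1(\cO[1/p],\Q_p(n)).
\]
\end{definition}

Up to sign this is independent of the basis. It is also unchanged if Chern characters replace Chern classes at both $p$ and $\infty$, as in the usual normalization of Borel's regulator.

Fix an odd prime $p$ unramified in $F$. Fix also a class $i$ modulo $p-1$ such that
\begin{equation}\label{branch}
u^i=-1\quad\text{for some }u\in\mu_{p-1}(\Z_p).
\end{equation}
This says that $i$ is not divisible by the largest power of $2$ dividing $p-1$, and it holds for every odd $i$. A {\sl weight} is an integer $n\ge2$ in the class $i$.

Let $\kappa$ be the cyclotomic character, write $t=\omega(t)\langle t\rangle$ for the Teichm\"uller decomposition, and put $\Lambda=\Z_p[[1+p\Z_p]]$. Let $\T$ be $\Lambda$ with $G_\Q$ acting by $\omega(\kappa)^i[\langle\kappa\rangle]$, and let
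\[
\bH=H^1(\cO[1/p],\T).
\]
This module is free of rank $r$ over $\Lambda$, by Lemma \ref{galois}. Fix a generator of $\Z_p(1)$. For each weight $n$ the map $[t]\mapsto t^n$ gives specializations $\spe_n:\Lambda\to\Z_p$ and $\spe_n:\bH\to H^1(\cO[1/p],\Z_p(n))$.

Let $E$ be the Galois closure over $\Q$ of the Hilbert class field of $F$, and let $E_\infty=E(\mu_{p^\infty})$. Since $p$ is unramified in $E$, there is $\gamma'\in G_E$ with $\kappa(\gamma')=u$. Let $c$ be complex conjugation.

\begin{definition}
An element $\gamma\in G_\Q$ is {\sl admissible} if $\gamma=c\gamma'g$ with $g\in G_{E_\infty}$.
\end{definition}

An admissible $\gamma$ acts on $E$ as $c$, and on $\T$ and $\Z_p(n)$ by a sign. So $\gamma^2$ lies in $G_E$ and acts trivially on these modules. For classes $f_k$ in $H^1(F,\T)$ or $H^1(F,\Z_p(n))$ we may therefore evaluate cocycles and put
\begin{equation}\label{locdef}
\loc_\gamma(f_1\wedge\dots\wedge f_r)=\det\bigl((\sigma_jf_k)(\gamma^2)\bigr).
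\end{equation}
Replacing some $\sigma_j$ by its conjugate changes this only by a sign.

Finally, use Chebotarev's theorem to fix a principal prime ideal $(\lambda)$, prime to $p$, whose norm $a$ satisfies $a^i\not\equiv1\pmod p$.

\section{Volumes}

Let $V$ be an $F$-vector space of dimension $n\ge 1$. Let $X=X(V)$ be the space of positive Hermitian forms on $V\otimes\R$, modulo a common scalar. Then $X=X^1\times\R^{r-1}$, where $X^1$ is the symmetric space of $\Sl(V\otimes\R)$. The product $\nu_n$ of the forms $\beta_2\wedge\dots\wedge\beta_n$ at the $r$ places is a volume form on $X^1$. Quotients are taken as orbifolds.

\begin{lemma}\label{volume}
For every $\cO$-lattice $L\subset V$, the volume of $X^1/\Sl(L)$ is
\[
v_n=\prod_{k=2}^n|\zeta_F^*(1-k)|.
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the invariant top form on $\Sl_n$ given by a Chevalley basis. The Tamagawa number of $\Sl_n$ is $1$ \cite{We}. Hence $\Sl(V\otimes\R)/\Sl(L)$ has volume $D^{(n^2-1)/2}\prod_{k=2}^n\zeta_F(k)$ for the measure that is $|\eta\wedge\bar\eta|$ at each place. The volume of $SU(n)$ for $|\eta|$ is $s_n=\prod_{k=2}^n(2\pi)^k/(k-1)!$.

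Under $g\mapsto gg^*$, the quotient of $|\eta\wedge\bar\eta|$ by $|\eta|$ is the measure $|\eta|$ on Hermitian matrices of determinant one. The form $y_2\wedge\dots\wedge y_n$ has integral $\pm1$ on $SU(n)$, so $|\beta_2\wedge\dots\wedge\beta_n|=(2\pi)^{n-1}|\eta|/s_n$. The volume we want is thus
\[
\prod_{k=2}^nD^{k-1/2}\zeta_F(k)\bigl((k-1)!^2(2\pi)^{1-2k}\bigr)^r,
\]
which equals $v_n$ by the functional equation.
\end{proof}

Choose $\alpha_1\in H^{r-1}(\cO[1/\lambda]^\times,\Q)$ taking the value $1$ on the fundamental class $[U]$, and pull it back by the determinant. Since $\det:\Gl(L)\to\cO^\times$ is onto,
\begin{equation}\label{glvol}
\int_{X/\Gl(L)}\alpha_1\nu_n=\pm v_n/w .
\end{equation}
The stable rational cohomology of the groups $\Gl_n(\cO[1/\lambda])$ is the exterior algebra on the duals of the spaces $K_{2j-1}(\cO[1/\lambda])_\Q$, for $j\ge1$. Each of these has dimension $r$. For $j\ge2$ let $\alpha_j$ be the product of the basis dual to the chosen one. The forms $\beta_j$ give primitive classes, so
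\begin{equation}\label{nuclass}
[\nu_n]=\pm\Reg_2\cdots\Reg_n\cdot\alpha_2\cdots\alpha_n .
\end{equation}

\section{Reduction theory}\label{sec:red}

Fix $n\ge2$. Put $V=F^n$, $L=\cO^n$, $\Gamma=\Gl(L)$, $\Delta=\Gl(L[1/\lambda])$ and $d=\dim X=n^2r-1$. We often use the following principle: if a central element $t$ of a group is such that $t-1$ is invertible on a module, then the homology with coefficients in that module vanishes.

Let $\cS(V)$ be the space of locally constant, compactly supported functions $V_\lambda\to\Q$ that are invariant under the scalars $\cO_\lambda^\times$. A subscript $0$ means that we require $\varphi(0)=0$. A prime means that we require Haar integral zero. The scalar $\lambda$ multiplies the Haar integral by $a^{-n}$, so adding a prime does not change the homology groups below. Let $\delta$ be the connecting map of
\[
0\to\cS_0'(V)\to\cS'(V)\to\Q\to0 .
\]

\begin{lemma}\label{vanish}
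Let $\Delta_P\subset\Delta$ be the stabilizer of a flag $0\subsetneq V_1\subsetneq\dots\subsetneq V_k\subsetneq V$.
\begin{enumerate}
\item If $V_1$ is not a hyperplane, then $H_j(\Delta_P,\cS(V))=0$ for $j\ge d-k$.
\item If $V_1$ is a hyperplane, then $H_j(\Delta_P,\cS(V_1))=0$ for $j\ge d-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Delta_P=\Delta_M\ltimes N$, and let $\fn$ be the Lie algebra of $N$ over $\Q$. If the blocks have sizes $n_s$, then $\Delta_M$ has rational homological dimension $r\sum n_s^2=d+1-\dim\fn$, by \cite{BS76}.

Let $\mathcal M$ be the coefficient module. The group $N$ is an increasing union of finitely generated nilpotent groups, each acting on each vector of $\mathcal M$ through a finite quotient. The nontrivial irreducible constituents have no homology. So $H_b(N,\mathcal M)=H_b(\fn)\otimes\mathcal M_N$, by Nomizu's theorem. It suffices to show that this module has no $\Delta_M$-homology unless $\dim\fn-b>k+1$.

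The module $\cS(V)_N$ has a filtration whose graded pieces are $\Q$ and the modules $\cS_0(V_s/V_{s-1})$, for $1\le s\le k+1$, twisted by the Haar integral on $V_{s-1}$. Let $v=\dim V_1$.
\begin{itemize}
\item For the piece $\Q$ and for $s=1$, let $t\in\Delta_M$ be $1$ on $V_1$ and $\lambda^{-1}$ on the other blocks. It acts trivially on the piece.
\item For $s\ge2$, let $t$ be $\lambda$ on $V_1$ and $1$ on the other blocks. It acts on the piece by $a^{-v}$.
\end{itemize}
In both cases $t$ is central. It acts by $\lambda$ on $\Hom_F(V/V_1,V_1)$, which has dimension $2rv(n-v)$ over $\Q$, and trivially on the rest of $\fn$. An eigenvalue of $t$ on $\bigwedge^b\fn$ is therefore a product of $f$ conjugates of $\lambda$, where $\dim\fn-b\ge2rv(n-v)-f$.

Taking norms, we see that the eigenvalue $1$ can occur on the tensor product only if $f=0$ in the first case, or $f=2rv$ in the second. In (1) we have $v\le n-2$, so
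\[
\dim\fn-b\ge2rv(n-v-1)\ge4(n-2)>n\ge k+1 .
\]
In (2) only the first case occurs, and $\dim\fn-b\ge2r(n-1)>2=k+1$.
\end{proof}

Let $W$ run through representatives of the $\Gamma$-orbits of hyperplanes, and put $L_W=L\cap W$. Identify $V/W$ with $F$ so that $L/L_W$ becomes a fractional ideal $\fb_W$ prime to $\lambda$. The $\fb_W$ run once through the ideal classes. As $(\lambda)$ is principal, the $W$ also represent the $\Delta$-orbits. Let $\Delta_W=\Delta_M\ltimes N$ be the stabilizer of $W$, so that $N=N_0[1/\lambda]$ with $N_0=\Hom(\fb_W,L_W)$. For $g\in\Delta_W$, write $g_W$ and $g''$ for its actions on $W$ and $V/W$.

Let $\cS^W\subset\cS_0(V)$ consist of the functions vanishing on $W_\lambda$. Integration along $W_\lambda$ gives a map
\[
\pr_*:\cS^W\to\cS_0(F)\otimes|\det g_W|_\lambda .
\]
The group $N$ acts trivially on the target. The central element that is $\lambda$ on $W$ and $1$ on $V/W$ shows that only the top homology of $N$ contributes to its homology. Trivialize that top homology by $[N_0]$. Then the edge map is an isomorphism
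\[
H_j(\Delta_M,\cS_0(F)\otimes\chi)\cong H_{j+2r(n-1)}(\Delta_W,\cS_0(F)\otimes|\det g_W|_\lambda),
\]
where $\chi(g)=\Nm(g'')^{1-n}$. Composing $\pr_*$, the inverse of this isomorphism, and the projection $g\mapsto g''$, we get
\[
\res_W:H_{j+2r(n-1)}(\Delta_W,\cS^W)\to H_j(\cO[1/\lambda]^\times,\cS_0(F)\otimes\chi).
\]

Write $[\lambda]$ for the action of $\lambda$ on functions. Over $\Q[[\lambda]^{\pm1}]$, the module $\cS(F)$ is free on the characteristic function $\varphi_0$ of $\cO_\lambda$, and $\cS_0(F)$ is free on $\varphi_1=(1-[\lambda])\varphi_0$. So the target of $\res_W$ vanishes for $j\ge r$, and is spanned by $[U]\otimes\varphi_1$ for $j=r-1$.

Put $\alpha=\alpha_1\alpha_2\cdots\alpha_{n-1}$, a class of degree $d-(2n-1)r$.

\begin{proposition}\label{cycles}
There are classes $\xi\in H_{(2n-1)r}(\Delta,\Q)$ and $\eta_W\in H_{(2n-1)r-1}(\Delta_W,\cS^W)$ with the following properties. The class $\xi$ is a cap product with $\alpha$, and $\delta\xi$ is the sum of the images of the $\eta_W$. Moreover
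\[
\langle\alpha_n,\xi\rangle=\pm\frac{v_n}{w\Reg_2\cdots\Reg_n},\qquad
\res_W\eta_W=\pm\frac{v_{n-1}\,[U]\otimes\varphi_1}{w^2(1-a^{n-1})\Reg_2\cdots\Reg_{n-1}},
\]
where the last sign is the same for all $W$.
\end{proposition}

\begin{proof}
Let $\overline X$ be the Borel--Serre bordification \cite{BS73}. It is a contractible manifold with corners on which $\Gl(V)$ acts, and $\overline X/\Gamma$ is compact. Its boundary is covered by contractible closed faces whose nerve is the Tits building. So there is a spectral sequence converging to $H^\Delta_*(\partial\overline X;\cS(V))$, in which a flag of length $k$ contributes $H_j(\Delta_P,\cS(V))$ in total degree $j+k-1$. By Lemma \ref{vanish}, the group $H^\Delta_{d-1}(\partial\overline X;\cS(V))$ is generated by the images of the groups $H_{d-1}(\Delta_W,\cS^W)$.

The characteristic function of $L_\lambda$ is $\Gamma$-invariant. Tensor it with the fundamental class of $(\overline X/\Gamma,\partial)$ to get a class in $H_d^\Delta(\overline X,\partial\overline X;\cS(V))$. Its boundary is the image of a sum $\sum\eta_W^0$, with $\eta^0_W\in H_{d-1}(\Delta_W,\cS^W)$. After adding a chain in $\partial\overline X$, we may represent the relative class by a chain whose boundary is exactly a sum of cycles representing the $\eta_W^0$. Now evaluate the coefficients at $0$. This gives an absolute cycle $\xi^0\in H_d(\Delta,\Q)$ with $\delta\xi^0=\sum\eta_W^0$, whose relative class is the image of the fundamental class. Put $\xi=\xi^0\cap\alpha$ and $\eta_W=\pm\eta_W^0\cap\alpha$, with the sign for which $\delta\xi=\sum\eta_W$.

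The form $\nu_n$ extends smoothly to $\overline X=\overline{X^1}\times\R^{r-1}$. Indeed, in the coordinates $t_j\ge0$ normal to a corner it is a product of factors $t_j^{m_j-1}dt_j$, with $m_j$ a positive integer, and of forms along the corner. It vanishes on the boundary for reasons of degree, so it defines a $\Delta$-equivariant relative class. Hence $\langle\alpha_1\nu_n,\xi^0\rangle$ is the integral (\ref{glvol}), and (\ref{nuclass}) gives the first formula.

We evaluate $\eta_W$ in the same way on the face of $W$, which is
\[
(N\otimes\R)\times\overline X(W)\times X(V/W).
\]
Let $dn$ be the invariant volume form on $N\otimes\R$ for which $N_0$ has covolume $1$. Let $\psi$ be the functional on $\cS(F)$ with $\psi\circ[\lambda]=a^{n-1}\psi$ and $\psi(\varphi_1)=1$. Then $(dn\wedge\nu_{n-1})\otimes(\psi\circ\pr_*)$ is a closed $\Delta_W$-invariant form with values in the dual of $\cS(V)$, and it vanishes on the boundary of the face. Multiply its relative class by $\alpha_1(\det g_W)\,\alpha_1(g'')$, transport it to the $\Delta$-translates of the face, and extend by zero. We obtain an equivariant class $\Psi_W$ of degree $d-1$ on $\partial\overline X$.

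The face of $W$ is the only face of $\overline X/\Gamma$ that $\Psi_W$ sees. By (\ref{glvol}) in ranks $n-1$ and $1$, its value on the boundary of our relative class is
\[
\pm\frac{v_{n-1}}{w}\cdot\frac1w\cdot\psi(\varphi_0)=\pm\frac{v_{n-1}}{w^2(1-a^{n-1})}.
\]
This is also its value on $\eta^0_W$, since it vanishes on the other summands.

On $\Delta_M$, the class $\alpha$ agrees with the corresponding class of $g_W$ modulo classes of positive degree in $g''$. Those drop out after multiplication by $\alpha_1(g'')$, because $\cS_0(F)\otimes\chi$ has no homology in degrees $\ge r$. So by (\ref{nuclass}) the value of $\Psi_W$ on $\eta_W^0$ is $\pm\Reg_2\cdots\Reg_{n-1}$ times the coefficient of $[U]\otimes\varphi_1$ in $\res_W\eta_W$. This gives the second formula. The sign is independent of $W$ because $\Gl(V)$ permutes the hyperplanes transitively and preserves all the orientations.
\end{proof}

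\section{Counting torsion points}

Fix an admissible $\gamma$ and an integer $m\ge1$, and put $R=\Z/p^m$. Choose a prime $\ell\nmid pa$ unramified in $E$, and a place of $\overline\Q$ above it whose Frobenius $\phi$ agrees with $\gamma$ on $E(\mu_{p^m})$. The primes of $F$ above $\ell$ are then $r$ primes $\fq_1,\dots,\fq_r$ of degree two. They split in the Hilbert class field, so $\fq_j=(\pi_j)$ is principal. Let $\Pi\cong\Z^r$ be the group generated by the $\pi_j$. We have $\ell\equiv-u\pmod{p^m}$, so $\ell^{2n}=1$ in $R$ for every weight $n$. Formula (\ref{locdef}), with $\phi$ in place of $\gamma$, defines $\loc_\phi$ with values in $R$.

Let $B$ be the quaternion algebra over $\Q$ ramified at $\ell$ and $\infty$. All local degrees of $F$ at these places are even, so $F$ splits $B$ and embeds in $M_r(B)$. Hence there is a supersingular abelian variety $A$ of dimension $r$ over $\overline\F_\ell$ on which $\cO$ acts. It has no points of order $\ell$. Its formal group is a product $\prod\mathcal G_j$, where $\mathcal G_j$ is the $\fq_j$-part. Each $\mathcal G_j$ has height two and slope $1/2$, so it has dimension one. Being a formal $\cO_{\fq_j}$-module of height one, it descends to the reduction of a Lubin--Tate group over $k_j=\cO/\fq_j$ on which $\pi_j$ is the Frobenius endomorphism.

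Choose generators of the Tate modules of $A$ over $\cO\otimes\Z_p$ and over $\cO_\lambda$. Trivialize Tate twists over $\overline\F_\ell$ by our generator of $\Z_p(1)$. For a fractional ideal $\fa$, the class of a point in $H^{2r}(A\otimes\fa,R)=\bigwedge^{2r}\Hom(\fa,R)$ is $\vartheta$ times the orientation class of $\fa$. The unit $\vartheta\in R^\times$ is independent of $\fa$, since the degree of an isogeny is the index of the lattices.

For a lattice $L$ of rank $n\ge1$ in $V$, let $\tA_L$ be the inverse limit of $A\otimes_\cO L$ under multiplication by $\lambda\ell$. The group $G=\Gl(L[1/\lambda])\times\Pi$ acts on it. Multiplication by $\ell$ is a universal homeomorphism, so it has no effect on \'etale cohomology. The map $\tA_{p^kL}\to\tA_L$ is a Galois covering with group $L/p^kL$.

The $\lambda$-power torsion points give a copy of $V_\lambda$ in each $\tA_{p^kL}$, and its compact open subsets $Z$ are closed. Let $o=H^{2nr}_{\{0\}}(A\otimes L,R)$. This is a copy of $R$ on which $\pi_j$ acts by $\ell^{-2n}$ and $\Gl(L[1/\lambda])$ acts trivially. From now on functions take values in $R$. We use Godement resolutions, so that group actions and traces are defined on complexes, and we work in the derived category of $R[G]$-modules.

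Put
\[
K_Z=\Rlim_kR\Gamma(\tA_{p^kL}\smallsetminus Z,R),
\]
where a transition map is restriction followed by trace. Let $K$ be the colimit of the $K_Z$ over all $Z$, and let $K_0$ be the colimit over those $Z$ that do not contain $0$. On the cohomology of $\tA_{p^kL}$, the traces are isomorphisms in degree $2nr$ and are divisible by $p$ in lower degrees. So $\Rlim R\Gamma(\tA_{p^kL},R)$ is a copy of $R$ in degree $2nr$. By purity, the cohomology with supports in $Z$ is the module of $o$-valued locally constant functions on $Z$, placed in degree $2nr$. The map between the two is the Haar integral.

It follows that $K$ and $K_0$ have no cohomology below degree $2nr-1$. In that degree their cohomology contains $\cS'(V)\otimes o$ and $\cS'_0(V)\otimes o$ respectively.

Let $M(Y)$ denote the $R$-valued measures on a compact open set $Y\subset L_p$. Restricting to the points $L/p^kL$ above the origin gives a map $K_0\to M(L_p)$. We thus obtain a class
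\[
T_L:\cS'_0(V)\otimes o\longrightarrow M(L_p)[2nr-1].
\]
If $0\notin Y$, the same recipe gives $K\to M(Y)$. So after restricting measures to such a $Y$, the class $T_L$ extends to $\cS'(V)\otimes o$. Let $\overline T_L$ be $T_L$ followed by the total mass.

Let $S$ be the spectrum of the completed local ring of $A\otimes L$ at $0$. Forgetting supports gives a map $o[-2nr]=R\Gamma_{\{0\}}(S,R)\to R\Gamma(S,R)=R$. This is the {\sl Euler class} $e$.

For the rest of this section $n$ is a weight and $L=\cO^n$. Thus $o=R$ and $e\in H^{2nr}(\Delta\times\Pi,R)$.

\begin{lemma}\label{stokes}
For $x\in H_{2nr}(\Delta\times\Pi,R)$ we have $\langle e,x\rangle=\pm\langle\overline T_L,\delta x\rangle$.
\end{lemma}

\begin{proof}
The cone of $K_0\to K$ is $o[1-2nr]$. Pass to the level $k=0$ and restrict to $S$. This maps the triangle $K_0\to K\to o[1-2nr]$ to the triangle
\[
R\to R\Gamma(S\smallsetminus0,R)\to o[1-2nr],
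\]
whose connecting map is $\pm e$. The short exact sequence defining $\delta$, placed in degree $2nr-1$, maps to the first triangle. The composite is the identity on the third terms and $\overline T_L$ on the first terms. Comparing the connecting maps gives the formula.
\end{proof}

We write $\approx$ for an equality in $R$ that holds after multiplication by a nonzero integer which may depend on $n$, but not on $m$ or $\ell$. The classes of Proposition \ref{cycles} do not depend on $m$ or $\ell$. A fixed multiple of them is $p$-integral and satisfies the stated relations integrally, so they may be used in such equalities.

\begin{lemma}\label{euler}
We have
\[
\langle e,\xi\times[\Pi]\rangle\approx\pm\langle\alpha_n,\xi\rangle\,\loc_\phi\bigl(c_n(x_1)\wedge\dots\wedge c_n(x_r)\bigr).
\]
\end{lemma}

\begin{proof}
The formal group of $A\otimes L$ is the product of the groups $\mathcal G_j\otimes L$, and $G$ preserves the factors. So $e=e_1\cdots e_r$, where $e_j$ is the Euler class of the $j$-th factor.

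Write $G=G_j\times\pi_j^\Z$, where $G_j$ is generated by $\Delta$ and the other $\pi_s$. On $\mathcal G_j\otimes L$ the group $G_j$ acts by automorphisms defined over $k_j$, and $\pi_j$ acts as the relative Frobenius. The absolute Frobenius acts trivially on the \'etale site. So the action of $\pi_j$ on geometric cohomology is that of a generator of $\Gal(\overline\F_\ell/k_j)$. Under the resulting identification
\[
H^*(G,R)=H^*(BG_j\times\Spec k_j,R(n)),
\]
the class $e_j$ is the arithmetic Euler class. By the self-intersection formula \cite{Ri}, it is the top Chern class of the tangent space. (The proof of that formula by blowing up is functorial, so it holds equivariantly.) The tangent space is $(L\otimes k_j)\otimes\tau$, where $\Delta$ acts on the first factor and $\tau$ is the character by which the $\pi_s$, for $s\ne j$, act.

We may ignore $\tau$. Indeed $c_1(\tau)$ vanishes over $\overline\F_\ell$, because a character of a free abelian group with values in $\overline\F_\ell^\times$ has a $p^m$-th root. The classes that vanish over $\overline\F_\ell$ form an ideal of square zero. So $\tau$ contributes only the term $c_{n-1}c_1(\tau)$, and this depends only on the geometric class $c_{n-1}\in H^{2n-2}(\Delta,R)(n-1)$. That class comes from $\Spec\cO[1/p\lambda]$, so it is $G_F$-invariant and is killed by a fixed integer. Thus $e_j\approx c_n(L\otimes k_j)$.

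The latter class is the restriction of the global Chern class, which is a map
\[
C_*(\Delta)\to R\Gamma(\cO[1/p\lambda],\Z_p(n))[2n].
\]
Up to a complex with finite cohomology, $R\Gamma(\cO[1/p\lambda],\Z_p(n))$ is free on the $c_n(x_k)$ in degree one. So a fixed multiple of the global class has the form $\sum b_k\otimes c_n(x_k)$, with $b_k\in H^{2n-1}(\Delta,\Z_p)$. By the definition of Soul\'e's map, $b_k$ is rationally the same multiple of the class dual to $x_k$, plus decomposable stable classes.

Such a decomposable class is killed by $\alpha$, since each of its monomials contains either a factor of $\alpha_2\cdots\alpha_{n-1}$ or at least two generators of degree one. Hence, up to the same fixed multiple, $\langle b_1\cdots b_r,\xi\rangle$ is $\langle\alpha_n,\xi\rangle$.

Let $\theta_1,\dots,\theta_r$ be the basis of $H^1(\Pi,R)$ dual to the $\pi_j$. The restriction of $c_n(x_k)$ to $k_j$ is $\pm\theta_j$ times the value of that cocycle on the Frobenius element of $\fq_j$. These values are the entries of the matrix that defines $\loc_\phi$, up to the order and signs of its rows. Multiplying the $e_j$ together gives the lemma.
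\end{proof}

Now we turn to rank one. Let $\fb$ be a fractional ideal prime to $\lambda$, and let $Y\subset\fb_p$ be compact open and stable under $(\cO\otimes\Z_p)^\times$. Let $\varphi\in\cS'(F)$, with $\varphi(0)=0$ if $0\in Y$. Let $f:R\to R$ satisfy $f(\ell^2t)=\ell^{-2}f(t)$; the function $t^{n-1}$ is an example. Then $f(\vartheta\Nm(v)/\Nm\fb)$ is a function of $v\in Y$ whose product with $o$ is invariant under $U\times\Pi$. That group has rank $2r-1$, so we may define
\[
I(\fb,\varphi,Y;f)\in R
\]
by evaluating $T_\fb$ on $[U\times\Pi]\otimes\varphi$ and integrating this function over $Y$. Put
\[
\varphi_2=(1-a[\lambda])\varphi_1\in\cS_0'(F).
\]

\begin{lemma}\label{cusp}
If $\res_W\eta_W=b\,[U]\otimes\varphi_1$, then
\[
(1-a^n)\langle\overline T_L,\eta_W\times[\Pi]\rangle\approx\pm b\,I(\fb_W,\varphi_2,(\fb_W)_p;t^{n-1}),
\]
with a sign independent of $W$.
\end{lemma}

\begin{proof}
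Write $\fb=\fb_W$ and $q=2r(n-1)$. Consider the projection $\pr:\tA_{p^kL}\to\tA_{p^k\fb}$, whose fibre is $\tA_{p^kL_W}$. If $Z$ does not meet $W_\lambda$, then $\pr(Z)$ does not contain $0$, and we may restrict from the complement of $Z$ to the complement of $\pr^{-1}\pr(Z)$.

In the limit over $k$ only the top cohomology of the fibre survives. So this restriction is a map $K_Z\to K_{\pr(Z)}[-q]$, twisted by that top cohomology. On the lowest cohomology it is $\pr_*$, since traces are compatible with the classes of points. Evaluation at the origin factors through it. Therefore, on $\Delta_W\times\Pi$ and on the functions in $\cS^W$ of integral zero,
\[
\overline T_L=\varepsilon\circ T_\fb\circ\pr_* .
\]
Here $\varepsilon$ is the following class of degree $q$. Let $C_k$ be the cohomology complex of the preimage of $\tA_{L_W}$ in $\tA_{p^kL}$. Then $\Rlim C_k$ is $M(\fb_p)[-q]$, with the same twist, and $\varepsilon$ is its map to $C_0$ followed by evaluation at the origin. The lower truncations of the $C_k$ form a pro-zero system, so $\varepsilon$ factors through the measures on a finite quotient of $\fb_p$.

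By the definition of $\res_W$, we need only the value of $\varepsilon$ on $[N_0]$, and it suffices to compute this on the Dirac measure at each $v\in\fb$. The components of the preimage that lie above $v$ form a copy of the tower $\tA_{p^kL_W}$. On it, $x\in N_0$ acts as the covering transformation $x(v)\in L_W$.

The cohomology of an abelian variety with coefficients in a $p$-primary local system is that of its Tate module. So the limit of this tower is computed by the Koszul complex of $L_W$ with coefficients in $M((L_W)_p)$. That complex is a resolution of $R[-q]$, and evaluation at the origin is the projection to its term of degree zero followed by the total mass. As a class for the covering group $L_W$, this takes the class of a point to $\pm\vartheta^{n-1}$ times the orientation class in $H^q(L_W,R)$.

The map $N_0\to L_W$ given by $x\mapsto x(v)$ has determinant $(\Nm(v)/\Nm\fb)^{n-1}$. Hence $\varepsilon([N_0])$ is integration against $\pm(\vartheta\Nm(v)/\Nm\fb)^{n-1}$, with a sign that depends only on $q$. Finally, $[U]\otimes\varphi_2=(1-a^n)[U]\otimes\varphi_1$ in the target of $\res_W$.
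\end{proof}

\section{$p$-adic volumes}\label{sec:padic}

For a weight $n$, put $P_n=\prod_{\fp\mid p}(1-\Nm\fp^{\,n-1})$.

\begin{proposition}\label{local}
For each admissible $\gamma$ there is an element $\Theta_\gamma\in\Lambda$ such that, for every weight $n$,
\[
\spe_n\Theta_\gamma=\pm w(1-a^n)P_n\loc_\gamma(z_n).
\]
\end{proposition}

\begin{proof}
First fix $m$ and $\ell$ as in the previous section. The number $I(\fb,\varphi_2,\fb_p;t^{n-1})$ depends only on the class of $\fb$, since multiplication by a scalar prime to $\lambda$ gives an isomorphism of all the data. Let $J_n$ be its sum over the ideal classes.

Apply Lemma \ref{stokes} to $\xi\times[\Pi]$. Evaluate its two sides by Lemmas \ref{euler} and \ref{cusp} and Proposition \ref{cycles}. The regulators $\Reg_2,\dots,\Reg_{n-1}$ cancel, and $v_n/v_{n-1}=|\zeta_F^*(1-n)|$. What remains is
\begin{equation}\label{key}
w(1-a^n)(1-a^{n-1})\loc_\phi(z_n)\approx\pm J_n .
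\end{equation}

Let $\fb_p^\times$ be the set of generators of $\fb_p$, and put $\varphi'=(1-a[\lambda])\varphi_0\in\cS'(F)$. Define an $R$-valued measure $\Theta$ on $(1+p\Z_p)/(1+p^m\Z_p)$ by
\[
\int g\,d\Theta=\sum_{[\fb]}I\bigl(\fb,\varphi',\fb_p^\times;\,t^{-1}\omega(t)^ig(\langle t\rangle)\bigr).
\]
The last function is extended by zero to the nonunits. It satisfies the required condition because $\langle\ell^2\rangle=1$ and $\omega(\ell^2)^i=1$ in $R$. The measure $\Theta$ does not depend on $n$, and its $n$-th moment is $\sum I(\fb,\varphi',\fb_p^\times;t^{n-1})$.

We compare this moment with $J_n$. Equivariance under $\lambda$ shows that replacing $\varphi$ by $[\lambda]\varphi$ multiplies $I(\fb,\varphi,Y;t^{n-1})$ by $a^{n-1}$; and $\varphi_2=(1-[\lambda])\varphi'$. If $\fa$ divides $p$, the towers attached to $\fb$ and $\fa\fb$ are cofinal, so
\[
I(\fb,\varphi_2,(\fa\fb)_p;t^{n-1})=\Nm\fa^{\,n-1}I(\fa\fb,\varphi_2,(\fa\fb)_p;t^{n-1}).
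\]
Inclusion and exclusion over the primes above $p$ now gives $(1-a^{n-1})\spe_n\Theta=P_nJ_n$. Since $1-a^{n-1}$ is a fixed nonzero integer, (\ref{key}) yields
\[
\spe_n\Theta\approx\pm w(1-a^n)P_n\loc_\phi(z_n).
\]

Now let $m$ tend to infinity. By Chebotarev's theorem we may choose the primes $\ell$ so that $\phi$ tends to $\gamma$ in the Galois group of the maximal extension of $\Q$ unramified outside $paD\infty$. Then $\loc_\phi(z_n)$ tends to $\loc_\gamma(z_n)$. Lift the measures $\Theta$ to the compact ring $\Lambda$, and let $\Theta_\gamma$ be the limit of a convergent subsequence. For each $n$, the integer implied by $\approx$ is independent of $m$, so the equality holds in the limit.
\end{proof}

\begin{theorem}\label{main}
Let $F$ be a totally complex field of degree $2r\ge4$, and let $p$ be an odd prime unramified in $F$. Let $i$ be a class modulo $p-1$ that is not divisible by the largest power of $2$ dividing $p-1$. There is an element
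\[
z\in\Bigl({\bigwedge}^r_\Lambda\bH\Bigr)\otimes\Q,
\]
unique up to sign, such that for every $n\ge2$ with $n\equiv i\pmod{p-1}$,
\[
\spe_nz=\pm\prod_{\fp\mid p}(1-\Nm\fp^{\,n-1})\cdot z_n .
\]
If $p\nmid h\cdot(2r)!$, then $z\in\bigwedge^r_\Lambda\bH$.
\end{theorem}

\begin{proof}
Let $\mathbf e$ generate $\bigwedge^r\bH$. The integer $w$ is prime to $p$. The element $1-\omega(a)^i[\langle a\rangle]$ is a unit of $\Lambda$ and specializes to $1-a^n$. For an admissible $\gamma$ with $\loc_\gamma(\mathbf e)\ne0$, put
\[
f_\gamma=\frac{\Theta_\gamma}{w\,(1-\omega(a)^i[\langle a\rangle])\,\loc_\gamma(\mathbf e)},
\]
an element of the fraction field of $\Lambda$. Suppose that $\spe_n\loc_\gamma(\mathbf e)\ne0$. Then $\loc_\gamma$ is injective on the line containing $z_n$, and Proposition \ref{local} gives $\spe_n(f_\gamma\mathbf e)=\pm P_nz_n$.

A nonzero element of $\Lambda$ has finitely many zeros. Hence two elements of the fraction field that agree up to sign at infinitely many weights agree up to sign. This proves uniqueness, and it shows that $f_\gamma$ is independent of $\gamma$ up to sign. Let $f$ be one of these elements, and put $z=f\mathbf e$.

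By Lemma \ref{galois}, for each height one prime $\mathfrak P\ne(p)$ there is a $\gamma$ with $\loc_\gamma(\mathbf e)\notin\mathfrak P$. So $f$ has no pole at $\mathfrak P$, and therefore $f\in\Lambda[1/p]$. Taking $\mathfrak P=\ker\spe_n$ gives the formula at every weight $n$. If $p\nmid h\cdot(2r)!$, then $p\nmid[E:\Q]$, and the same argument applies to $\mathfrak P=(p)$.
\end{proof}

\begin{corollary}\label{kummer}
Suppose in addition that $p\nmid h\cdot(2r)!$. Then $z_n$ lies in $\bigwedge^rH^1(\cO[1/p],\Z_p(n))$ for every weight $n$. If two weights satisfy $n\equiv n'\pmod{(p-1)p^{k-1}}$, then $P_nz_n$ and $P_{n'}z_{n'}$ have the same image, up to sign, in $\bigwedge^rH^1(\cO[1/p],\Z/p^k(n))$.
\end{corollary}

\begin{proof}
The numbers $P_n$ are $p$-adic units, and $\spe_n\equiv\spe_{n'}\pmod{p^k}$.
\end{proof}

To obtain functions from $z$, one applies local maps at $p$. We state the simplest case. Suppose that $p$ splits completely in $F$, and let $\Phi=\{\fp_1,\dots,\fp_r\}$ be any set of $r$ primes above $p$. Let $\Reg_{n,\Phi}$ be the determinant of the Bloch--Kato logarithms of the $c_n(x_k)$ at the $\fp_j$.

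\begin{corollary}\label{Lp}
There is an Iwasawa function $\zeta_{F,\Phi}\in\Lambda[1/p]$ whose value at each weight $n$ is
\[
\pm\left(\frac{(1-p^{-n})(1-p^{n-1})}{(n-1)!}\right)^{r}\frac{\Reg_{n,\Phi}}{\Reg_n}\;\zeta_F^*(1-n).
\]
\end{corollary}

\begin{proof}
The Coleman map $H^1(\Q_p,\T)\to\Lambda$ is $\Lambda$-linear. At $n\ge2$ it specializes to the Bloch--Kato logarithm multiplied by $\pm(1-p^{-n})/\bigl((1-p^{n-1})(n-1)!\bigr)$; see \cite{PR94}. Apply to $z$ the exterior product of these maps at $\fp_1,\dots,\fp_r$, and note that $P_n=(1-p^{n-1})^{2r}$.
\end{proof}

Condition (\ref{branch}) comes from a real limitation of the method. A prime $\ell$ detects the $+1$ eigenspace of its Frobenius, while the size of $H^1$ is governed by the $-1$ eigenspace of complex conjugation. So the Frobenius has to act as $-c$ on the representation induced from $\Q_p(n)$. Our Frobenius elements act on $F$ as $c$, and (\ref{branch}) supplies the missing sign.

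\appendix

\section{Iwasawa cohomology}

\begin{lemma}\label{galois}
The $\Lambda$-module $\bH$ is free of rank $r$. Let $\mathbf e$ generate $\bigwedge^r\bH$, and let $\mathfrak P$ be a height one prime of $\Lambda$ that does not contain $[E:\Q]$. Then $\loc_\gamma(\mathbf e)\notin\mathfrak P$ for some admissible $\gamma$.
\end{lemma}

\begin{proof}
Put $\bH_E=H^1(\cO_E[1/p],\T)$. The element $\gamma'$ acts on $\T$ by $-1$, so the residual representation has no invariants. Hence $\bH$ and $\bH_E$ are kernels of maps between free $\Lambda$-modules of finite rank. They are therefore reflexive, and so free. Also $\bH$ is the module of invariants of $\Gal(E/F)$ in $\bH_E$.

The corresponding groups $H^2$ are torsion, by Iwasawa's theorem on the weak Leopoldt conjecture; see \cite[Chapters X and XI]{NSW}. The Euler characteristic formula then shows that $\bH$ has rank $r$. It also shows that, for an irreducible representation $\rho$ of $\Gal(E/\Q)$, the invariants in $\rho\otimes\bH_E$ have rank $m_\rho$, the rank of the $-1$ eigenspace of $c$ on $\rho\otimes\T$.

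Let $\mathbf k$ be a finite extension of the residue field of $\mathfrak P$ over which all the $\rho$ are defined. Put $\mathcal V_\rho=\rho\otimes\T\otimes_\Lambda\mathbf k$. These representations are absolutely irreducible and pairwise nonisomorphic. The prime $\mathfrak P$ is principal, so $\bH_E/\mathfrak P$ injects into $H^1(E,\T/\mathfrak P)$. As $[E:\Q]$ is invertible at $\mathfrak P$, we obtain subspaces $H_\rho\subset H^1(\Q,\mathcal V_\rho)$ of dimension $m_\rho$. By Shapiro's lemma, $\bH\otimes\mathbf k$ is the sum of the $H_\rho$ over the constituents of $\operatorname{Ind}_F^\Q1$, counted with multiplicity.

The element $\gamma'$ is central in $\Gal(E_\infty/\Q)$ and acts on $\mathcal V_\rho$ by $-1$. So restriction to $G_{E_\infty}$ is injective on $H_\rho$. Consider the homomorphism
\[
G_{E_\infty}\longrightarrow\bigoplus_\rho\Hom(H_\rho,\mathcal V_\rho).
\]
Its image spans a $G_\Q$-submodule of a semisimple module. If that submodule were proper, some nonzero class in some $H_\rho$ would vanish on $G_{E_\infty}$. So the image spans the whole space. The image is also stable under the scalars by which $G_E$ acts, and these generate an infinite subring of $\mathbf k$. It is therefore Zariski dense.

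Let $\gamma=\gamma_0g$, with $\gamma_0=c\gamma'$ and $g\in G_{E_\infty}$. For a cocycle $f$ with values in $\mathcal V_\rho$ we have
\[
f(\gamma^2)=(1+\gamma_0)\bigl(f(\gamma_0)+f(g)\bigr).
\]
Since $\gamma_0$ acts as $-c$, the operator $1+\gamma_0$ maps onto the $-1$ eigenspace of $c$, which has dimension $m_\rho$. By density we can choose $g$ so that, for every $\rho$, the map $f\mapsto f(\gamma^2)$ is an isomorphism from $H_\rho$ to this eigenspace.

Evaluation at $\gamma^2$ then identifies $\bH\otimes\mathbf k$ with the $\gamma$-invariants of $\operatorname{Ind}_F^\Q(\T\otimes\mathbf k)$. The element $\gamma$ exchanges the coordinates indexed by $\sigma_j$ and $c\sigma_j$. So these invariants project isomorphically onto the coordinates indexed by $\sigma_1,\dots,\sigma_r$. The determinant of the composite is the image of $\loc_\gamma(\mathbf e)$ in $\mathbf k$, which is therefore nonzero.
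\end{proof}

\end{document}
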